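\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}

\begin{document}

\title{Generalized polygons definable in algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{51E12, 14M15, 03C60.}

\begin{abstract}
We classify the infinite generalized polygons definable in an algebraically closed field of any characteristic. In particular, every such hexagon is a split Cayley hexagon or its dual.
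\end{abstract}

\maketitle

\section{Introduction}

A {\it generalized $n$-gon}, $n\geq 3$, is a bipartite graph of diameter $n$ and girth $2n$ in which every vertex has at least three neighbours. J. Tits \cite{Ti} introduced these graphs as the geometries of simple algebraic groups of rank two. Free constructions give examples for every $n$, so a classification requires some additional structure. W. Feit and G. Higman \cite{FH} proved that $n\in\{3,4,6,8\}$ for finite polygons. N. Knarr \cite{Kn} and L. Kramer \cite{Kr} proved that $n\in\{3,4,6\}$ for compact connected polygons of finite dimension. Kramer and K. Tent \cite{KT} considered polygons whose points and lines form varieties and whose geometric operations are morphisms. Over an algebraically closed field of characteristic zero, they showed that the only examples are the buildings of types $A_2$, $B_2$ and $G_2$.

Call a polygon {\it definable} in an algebraically closed field $K$ if its sets of points, lines and edges are constructible sets over $K$. No continuity is imposed on the operations. The theorem of Kramer and Tent leaves open the following problem.

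\begin{problem}\label{prob}
Classify the infinite generalized polygons definable in an algebraically closed field.
\end{problem}

The three buildings are not the only solutions, since the slanted symplectic quadrangles of T. Grundh\"ofer, M. Joswig and M. Stroppel \cite{GJS} are definable. We solve Problem~\ref{prob} in all characteristics. The examples are described in Subsection~\ref{subsec:ex}.

\begin{theorem}\label{MT}
Let $\Gamma$ be an infinite generalized polygon definable in an algebraically closed field $K$. Then $\Gamma$ or its dual is isomorphic to one of the following:
\begin{enumerate}
\item the projective plane over $K$;
\item the symplectic quadrangle $W(K)$;
\item the slanted symplectic quadrangle over $K$;
\item the Tits quadrangle $T_2(\cH\setminus\{x\})$, where ${\rm char}\,K=2$;
\item the Payne quadrangle $P(\cH;x,y)$, where ${\rm char}\,K=2$; or
\item the split Cayley hexagon over $K$.
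\end{enumerate}
Here $\cH$ is a conic together with its nucleus, and $x,y$ are distinct points of the conic.
\end{theorem}

In Section~2, we show that the two projections of the set of edges are fibrations in rational curves. In Section~3, we prove that this double fibration is birational to that of a flag variety of rank two. This is a birational counterpart of the characterization of complex flag manifolds by smooth $\P^1$-fibrations \cite{OSWW}. As there, we extract Cartan numbers from towers of Bott--Samelson type. Our varieties are not complete, so valuations take the place of intersection numbers. In Section~4, we show that a definable polygon is determined in codimension one, and we find all possible modifications of a building in codimension one. Sections~5 and~6 decide which of them occur.

\subsection{Notation and Conventions}
We refer to \cite{VM} for generalized polygons.
\begin{itemize}
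\item $p$ is the characteristic exponent of $K$, and $R=\Z[1/p]$.
\item Points are taken in an algebraically closed field $\Omega$ of infinite transcendence degree over $K$. The $\Omega$-points of a definable $n$-gon again form an $n$-gon.
\item $K(a)$ is the perfect closure of the field generated by a tuple $a$. We write $\dim(a/b)$ for the transcendence degree of $K(a,b)$ over $K(b)$, and $\dim a$ if $b$ is empty. Unless another base is named, {\it conjugate} and {\it equivariant} refer to ${\rm Aut}(\Omega/K)$. The {\it locus} of $a$ is the $K$-variety with generic point $a$.
\item Rational functions, birational maps and open immersions are understood after inverting Frobenius. Orders of vanishing therefore lie in $R$.
\item A {\it flag} is an edge. The {\it panel} $\Gamma(x)$ is the set of neighbours of $x$. A {\it path} is a walk without backtracking. A path of length less than $n$ is the unique geodesic between its ends.
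\item Vertices at distance $n$ are {\it opposite}. If $d(x,y)=n-1$, the {\it projection} of $y$ on $x$ is the neighbour of $x$ nearest to $y$. Projection gives a definable bijection between opposite panels. Two vertices of the same type have a common opposite.
\end{itemize}

\section{Preliminaries}

\subsection{The examples}\label{subsec:ex}
A {\it split polygon} $\Delta$ is the building of a simple algebraic group $G$ of rank two. These are (1), (2) and (6) of Theorem~\ref{MT} and their duals. The group $G$ is transitive on pairs of vertices with given types and distance.

The vertices of one type form the closed orbit $X\subset\P(V)$, where $V$ is a simple module with fundamental highest weight. Panels are straight lines in $\P(V)$. The vertices in $X$ that are not opposite a vertex $y$ of the opposite type form the irreducible section of $X$ by the hyperplane $y^\perp$. If $n$ is even, $\perp$ refers to an invariant nondegenerate form on $V$. The two values of $\dim V$ are as follows (see \cite{Lu}):
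\begin{equation}\label{eq:dim}
\begin{array}{ll}
n=4: & (4,5)\text{ if }p\neq2,\quad (4,4)\text{ if }p=2;\\
n=6: & (7,14)\text{ if }p\neq2,3,\quad (6,14)\text{ if }p=2,\quad (7,7)\text{ if }p=3.
\end{array}
\end{equation}

The quadrangle $W(K)$ consists of the points and isotropic lines of a symplectic $\P^3$. It has a definable duality if $p=2$. Fix a point $o$. The {\it slanted quadrangle} \cite{Pa1,GJS} has point set $\P^3\setminus o^\perp$. Its lines are the lines not contained in $o^\perp$ that are isotropic or pass through $o$.

Let $p=2$, and place $\cH$ in the plane at infinity of $\A^3$. Let $u\in\cH$. The points of $T_2(\cH\setminus\{u\})$ are the affine points, the affine planes containing the direction $u$, and a symbol $\infty$. Its lines are the affine lines with direction in $\cH\setminus\{u\}$, together with these directions. Incidence is the natural one, and $\infty$ lies on all directions. If $u$ is the nucleus, this quadrangle is split \cite[Chapter~3]{PT}.

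The points of $P(\cH;x,y)$ are the affine points and the affine planes containing exactly one of the directions $x,y$. Its lines are the affine lines with direction in $\cH\setminus\{x,y\}$; see \cite{Pa2}. Both constructions give quadrangles over all fields $\F_{2^m}$ with $m\geq 2$. Hence they do so over $\overline\F_2$, and over every algebraically closed field of characteristic two.

\subsection{Panels}
From now on, $\Gamma$ is an infinite definable $n$-gon with points $P$, lines $L$ and flags $F$. The number $a(x)=\dim\Gamma(x)$ depends only on the type of $x$. Given the type of $x_0$, a path $x_0,\ldots,x_{n+1}$ is determined by its first and last flags. Sorting flags by their distance from a fixed flag gives
$$N:=\dim F=a(x_1)+\cdots+a(x_n).$$

\begin{lemma}\label{lem:irr}
Every panel is infinite and has exactly one irreducible component of maximal dimension. The same holds for $F$.
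\end{lemma}

\begin{proof}
Take a flag $e_0=\{x_0,x_1\}$ of dimension $N$, labelled so that $a(x_0)>0$. We extend it to a path with flags $e_j=\{x_j,x_{j+1}\}$, requiring that $e_j$ have dimension $a(x_j)$ over the preceding flags.

Let $e_1$ be any admissible first step. Then $\dim e_1=N$ and $\dim(e_0/e_1)=a(x_1)$. Choose for $e_2$ an independent conjugate of $e_1$ over $x_2$. Then choose $e_3$ so that $(e_2,e_3)$ is conjugate to $(e_1,e_0)$. As $e_3$ is conjugate to $e_0$, we can continue so that the locus of $e_n$ does not depend on the choice of $e_1$.

Since $\dim(e_n/e_0)=N$, the resulting flags $e_n$ are conjugate over $\overline{K(e_0)}$. The pair $(e_0,e_n)$ determines $e_1$, so all admissible $e_1$ are conjugate over this field. This excludes $a(x_1)=0$, where there would be at least two choices, both algebraic over $e_0$. It also proves the assertion for $\Gamma(x_1)$. We may now interchange the types. The assertion for $F$ follows by sorting flags as above.
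\end{proof}

Flags and vertices of maximal dimension for their type are called {\it generic}. Choose smooth irreducible open neighbourhoods $P^\circ,L^\circ,F^\circ$ of the generic points such that the two projections of $F^\circ$ are flat with geometrically irreducible fibers.

Fix the type of $x_0$, and let $W$ be the variety of walks $x_0,\ldots,x_{n+1}$ with all flags in $F^\circ$. It is irreducible of dimension $2N$. For $1\leq j\leq n$, the subvariety $B_j=\{x_{j-1}=x_{j+1}\}$ is irreducible of codimension $a(x_j)$. The first and last flags define a dominant morphism
$$\rho:W\to Y:=F^\circ\times F^\circ,$$
which is injective on $U:=W\setminus(B_2\cup\cdots\cup B_{n-1})$.

\begin{proposition}\label{prop:curve}
We have $a(x)=1$ for all $x$, so $N=n$. The variety $F^\circ$ is birational to $P^\circ\times\A^1$ over $P^\circ$, and to $L^\circ\times\A^1$ over $L^\circ$. Both $P^\circ$ and $L^\circ$ are rational.
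\end{proposition}

\begin{proof}
On $B_2$, the vertex $x_2$ can move in the panel of $x_1=x_3$ without changing the value of $\rho$. We apply van der Waerden's purity argument. Let $w$ be a general point of $B_2$, and let $f$ be a function regular at $w$ and nonconstant on a curve through $w$ in its fiber. The extension of function fields given by $\rho$ is purely inseparable. Thus a power of $f$ equals $g/h$, with $g,h$ coprime in the regular local ring of $Y$ at $\rho(w)$.

The function $h$ must vanish at $\rho(w)$. A component of $\{h\circ\rho=0\}$ through $w$ is a divisor mapped into $\{g=h=0\}$, so it is contracted. It cannot meet $U$, and therefore it is $B_2$. Hence $a(x_2)=1$, for either type.

The closure $Z$ of $\rho(B_2)$ now has codimension two. A divisor over $B_2$ in the normalization of $W$ gives a divisorial valuation centred at $Z$. By Abhyankar's theorem \cite[Proposition~3]{Ab}, the residue field of such a valuation is a rational function field over a finite extension of $K(Z)$. So the geometric generic fiber of $B_2\to Z$, which is the curve in $\Gamma(x_1)$, has genus zero.

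Projecting an independent generic vertex $c$ on $x_1$ gives a point of this curve over $K(x_1,c)$. Specializing $c$ to a general $K$-point gives a point over $K(x_1)$. This proves the second assertion. Finally, the paths of length $n-1$ from a general $K$-rational vertex give rational parametrizations of $P^\circ$ and $L^\circ$.
\end{proof}

A path $x_0,\ldots,x_j$ is {\it free over} a tuple $b$ if $\dim(x_1,\ldots,x_j/b,x_0)=j$. By Lemma~\ref{lem:irr}, all such paths from $x_0$ are conjugate over $K(b,x_0)$. A path of length $j$ is {\it generic} if its dimension is $n-1+j$. Equivalently, it is free and starts at a generic vertex.

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item On a path free over a vertex $b$, the distance from $b$ increases until it reaches $n$, and then alternates between $n-1$ and $n$.
\item A nongeneric flag is algebraic over one of its vertices.
\item On a free path, $\dim x_j=\min\{\dim x_0+j,\,n-1\}$.
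\end{enumerate}
\end{lemma}

\begin{proof}
If $0<d(x,b)<n$, the only neighbour of $x$ nearer to $b$ is algebraic over $(x,b)$. This gives (1). Suppose that a flag $e$ is transcendental over both of its vertices. Then all flags of a free continuation of $e$ are conjugate to $e$. After $n$ steps we reach one of dimension $n$. This gives (2), and (3) follows from (2).
\end{proof}

\section{The generic part of a definable polygon}

Our aim in this section is the following.

\begin{theorem}\label{thm:gen}
We have $n\in\{3,4,6\}$, and the graph of generic flags of $\Gamma$ is equivariantly isomorphic to that of a split $n$-gon.
\end{theorem}

\subsection{Cartan numbers}
By Proposition~\ref{prop:curve}, we may take $P^\circ$ and $L^\circ$ open in $\A^{n-1}$, and $F^\circ$ open in both $P^\circ\times\A^1$ and $L^\circ\times\A^1$. Let $t_x$ be the resulting coordinate on the panel of $x$. For a walk, put
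$$\delta_j=t_{x_j}(x_{j+1})-t_{x_j}(x_{j-1}).$$
The first flag and $\delta_1,\ldots,\delta_n$ identify $W$ with an open subset of $F^\circ\times\A^n$, and $B_j=\{\delta_j=0\}$. By Zariski's main theorem, $\rho|_U$ is an open immersion.

The locus of the two ends of a generic path of length $n-2$ is a hypersurface in $\A^{n-1}\times\A^{n-1}$. Let $\Phi$ be its irreducible equation; there is one for each starting type. For functions of a walk, we write $f\sim g$ if $f/g$ is a product of nonzero rational functions, each depending on a single flag of the walk.

\begin{lemma}\label{lem:prod}
On a generic path of length $n$, we have
$$\Phi(x_0,x_n)\sim\delta_1^{m_1}\cdots\delta_{n-1}^{m_{n-1}},$$
where the $m_j\in R$ are positive, and $m_1,m_{n-1}$ are integral powers of $p$.
\end{lemma}

\begin{proof}
The function $\Phi(x_0,x_n)$ vanishes on $B_1,\ldots,B_{n-1}$. On $Y$ it defines a prime divisor. Since $\rho|_U$ is an open immersion, its only zero on $U$ is $B_1$, and the order there is a unit of $R$. Reversing the path gives the same for $m_{n-1}$. After division by the powers of the $\delta_j$, we obtain a unit.

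It remains to prove the following claim. If a function $u(x_0,\ldots,x_{j+1})$ has no zero or pole along any divisor of walks whose generic member has only generic flags, then $u\sim1$.

Let $E=K(x_0,\ldots,x_j)$. After raising $u$ to a power of $p$, factor it over $E$ as a function of $t=t_{x_j}(x_{j+1})$. A zero or pole transcendental over $K(x_j)$ would give a divisor of the excluded kind. Moreover, $K(x_j)$ is algebraically closed in $E$. Hence all monic irreducible factors have coefficients in $K(x_j)$, and depend only on the last flag. The remaining factor lies in $E$ and satisfies the same hypothesis. The claim follows by induction.
\end{proof}

\begin{proposition}\label{prop:cartan}
Let $\nu_0,\nu_1$ be the values of $m_2/m_1$ for the two starting types. Then $\nu_0\nu_1=4\cos^2(\pi/n)$. Consequently $n\in\{3,4,6\}$, and one of $\nu_0,\nu_1$ is an integral power of $p$.
\end{proposition}

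\begin{proof}
Two independent generic flags lie on a unique cycle $(x_i)_{i\in\Z/2n}$. Any two antipodal flags determine this cycle, so they are again independent and generic. Set
$$\Lambda=\Bigl\{r\in R^{\Z/2n}\ \Big|\ \prod_i\delta_i^{r_i}\sim1\Bigr\}.$$
We claim that an element of $\Lambda$ with two consecutive zero coordinates is zero.

The walks $x_0,x_1,\ldots,x_{n+1}$ and $x_1,x_0,x_{-1},\ldots,x_{n+1},x_n$ give two varieties $W$ and $W'$, both birational to $Y$. Let $v_j$ be the valuation of $B_j\subset W$. At the generic point of $B_j$, deleting the backtrack leaves a generic path of length $n-1$ from $x_0$ to $x_{n+1}$. Prefixing $x_1$ and appending $x_n$ gives a point of the open set $U'\subset W'$ with the same image in $Y$. Since $U'\to Y$ is an open immersion, this point is the centre of $v_j$ on $W'$.

All its flags are generic, and it can backtrack only at $x_0$ and $x_{n+1}$. Therefore every $r\in\Lambda$ satisfies
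$$r_j+v_j(\delta_0)\,r_0+v_j(\delta_{n+1})\,r_{n+1}=0\qquad(1\leq j\leq n).$$
For $j=1$, it backtracks at $x_{n+1}$, so $v_1(\delta_{n+1})>0$. Thus $r_0=r_1=0$ implies $r_{n+1}=0$, and then $r_2=\cdots=r_n=0$. Repeating this from the position $n$ proves the claim.

Apply Lemma~\ref{lem:prod} to the two paths from $x_i$ to $x_{i+n}$, and divide. We obtain $r^{(i)}\in\Lambda$ with
$$r^{(i)}_i=r^{(i)}_{i+n}=0,\qquad r^{(i)}_{i\pm j}=\pm m_j/m_1\quad(0<j<n),$$
where the exponents belong to the type of $x_i$. Put $\nu_i=r^{(i-1)}_{i+1}$, which depends only on the parity of $i$. Comparing the coordinates $i$ and $i+1$, the claim gives
$$r^{(i-1)}+r^{(i+1)}=\nu_i\,r^{(i)}.$$
The numbers $y_i=-\sqrt{\nu_i}\,r^{(i)}_0$ satisfy $y_{i-1}+y_{i+1}=\sqrt{\nu_0\nu_1}\,y_i$. They vanish for $i=0,n$ and are positive in between. Hence $\sqrt{\nu_0\nu_1}=2\cos(\pi/n)$. Since $\nu_0\nu_1$ is rational, it is $1$, $2$ or $3$. Each of these is a unit or a prime of $R$, so one factor is a unit.
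\end{proof}

\subsection{A projective embedding}
We name the types so that $m_2/m_1$ is a power of $p$ for paths starting at a point. Replacing the coordinates $t_x$ by Frobenius powers, separately for the two types, we may assume that $m_1=m_2=1$ for these paths.

Let $V$ be the finite-dimensional space spanned by the polynomials $\phi(x)=\Phi(x,\cdot\,)$, where $x$ runs over generic points. Let $X\subset\P(V)$ be the closure of the image of $\phi$.

We shall use the following observation, over any base field.
\begin{itemize}
\item[$(*)$] A rational function taking equal values at the ends of a generic path of length two is constant.
\end{itemize}
Indeed, the ends of a generic path of length $n-1$ or $n$ are independent.

\begin{lemma}\label{lem:emb}
\begin{enumerate}
\item The map $\phi:P^\circ\dashrightarrow X$ is birational.
\item The panel of a generic line $\ell$ is mapped birationally onto a straight line $\P(E_\ell)$, and $E_\ell$ determines $\ell$.
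\item For a generic point $z$, the generic lines through $z$ are the generic members of the pencil with vertex $\phi(z)$ in a plane $\P(\Pi_z)\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\phi(x)$ and $\phi(x')$ are proportional. Let $y$ be the end of a path of length $n-2$ from $x$, free over $x'$. Then $(x',y)$ is a generic zero of $\Phi$, so $d(x',y)=n-2$. Lemma~\ref{lem:free}(1) gives $x=x'$.

(2) In Lemma~\ref{lem:prod}, the vertices $x_2,\ldots,x_{n-1}$ depend only on $\ell=x_1$ and $y=x_n$. So, as a function of $y$, the polynomial $\phi(x_0)$ is proportional to $(t_\ell(x_0)-\tau(y))\,b(y)$. Here $\tau$ and $b$ depend on $\ell$, but not on $x_0$. This gives the straight line. It determines $\ell$, because two lines have at most one common point.

(3) Take $x_2=z$, and let $H_z=\{\Phi(z,\cdot\,)=0\}$. Since $m_2=1$, the restriction of $\phi(x_0)$ to $H_z$ is likewise proportional to $(t_z(x_1)-\tau(y))\,b(y)$, where now $\tau$ and $b$ depend only on $z$. These restrictions span a space of dimension at most two.

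By Lemma~\ref{lem:prod}, when $y$ moves in a generic panel, the elements of $V$ restrict to linear polynomials in $t^{m_{n-1}}$, up to a common factor. An element vanishing on $H_z$ is therefore proportional to $\phi(z)$ on each generic panel. By $(*)$, it is a multiple of $\phi(z)$. Thus the spaces $E_\ell$ with $\ell\in\Gamma(z)$ generic span a space $\Pi_z$ of dimension at most three. They form a one-dimensional family, which proves (3).
\end{proof}

We identify generic points with their images. Let $\cL$ be the locus of $E_\ell$ in the Grassmannian, and put
$$\cF=\{(v,E)\mid E\in\cL,\ v\in\P(E)\}.$$
The generic points of $\cF$ are the generic flags of $\Gamma$.

If $n$ is even, then $\Phi(y,x)=\pm\Phi(x,y)$. So $\Phi$ is given by a nondegenerate symmetric or skew form $\langle\ ,\ \rangle$ on $V$. The ends of a generic path of length $n-2$ between points are orthogonal. By specializing to walks that backtrack, the same holds for every smaller even length.

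\begin{lemma}\label{lem:elation}
Assume that $n=6$. Let $a,b$ be a basis of $E_\ell$, where $\ell$ is generic, and put $N_\ell(v)=\langle v,a\rangle b-\langle v,b\rangle a$. Then $1+sN_\ell$ preserves $\cL$ for all $s\in\Omega$.
\end{lemma}

\begin{proof}
Let $m$ be a generic line independent of $\ell$. A generic path of length six from $\ell$ to $m$ passes through three points $x,z,y$, with $x$ on $\ell$ and $y$ on $m$. Take two further independent such paths, with points $x',z',y'$ and $x'',z'',y''$. Any two of the paths form a cycle of dimension $12$. In particular, $z$ and $z'$ are independent, and $x$ is transcendental over $(z,z')$.

The spaces $E_\ell$ and $E_m$ are isotropic. We have $\langle x,y\rangle=\langle x',y'\rangle=0$, whereas $\langle x,y'\rangle$ and $\langle x',y\rangle$ are nonzero. Hence $S=E_\ell\oplus E_m$ is nondegenerate, and the straight lines $xy$, $x'y'$, $x''y''$ are pairwise disjoint. Since $z\perp S$, we have $z\notin\P(S)$.

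The lines $xy=\P(\Pi_z\cap z'^\perp)$ and $x'y'=\P(\Pi_{z'}\cap z^\perp)$ are defined over $K(z,z')$. Let $w$ be a point of $xy$ that is generic over all the data. It is conjugate to $x$ over $K(z,z')$. Transporting $\ell$, we get a generic flag $\{w,k\}$ such that $\P(E_k)$ meets $x'y'$, and we see that $z\in\P(\Pi_w)$. It follows that $E_k=\Pi_w\cap S$. This description does not involve $z'$, so $\P(E_k)$ also meets $x''y''$.

On the other hand, $N_\ell(y)$ is a nonzero vector of $E_\ell$ orthogonal to $y$, hence a multiple of $x$. The same applies to $y'$ and $y''$. Thus $w=(1+sN_\ell)y$ for a generic $s$, and $\P((1+sN_\ell)E_m)$ is a line through $w$ meeting $x'y'$ and $x''y''$. There is only one such line, so $(1+sN_\ell)E_m=E_k\in\cL$. The lemma follows by specialization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
If $n=3$, the surface $X$ is the plane $\P(\Pi_z)$, and $\cF$ is its flag variety.

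If $n=4$, two independent generic points lie in a common plane $\P(\Pi_z)\subset X$. So $X$ is linear, that is, $X=\P(V)=\P^3$. The form is alternating, and the threefold $\cL$ consists of all isotropic lines.

Assume that $n=6$. Let $G$ be the reduced identity component of the stabilizer of $\cL$ in ${\rm PGL}(V)$. In the notation of the last proof, $N_\ell$ kills $z$ and $x$, and sends $y$ to a nonzero multiple of $x$. So the stabilizer $G_z$ induces on $\Pi_z$ the transvections
$$v\mapsto v+s\det(z,x,v)\,x$$
for generic $x\in\Pi_z$, hence for all $x$. These act transitively on $\P(\Pi_z)\setminus\{z\}$. Therefore the flags of $\cF$ at $z$ lie in one orbit, and so do the flags $(v,E)$ with $z\in\P(E)$ and $v\neq z$. Using two generic points of a generic line, we see that all flags on this line lie in one orbit.

The orbit of a generic flag is thus a union of fibers of both $\cF\to X$ and $\cF\to\cL$. Starting from that flag, saturate alternately by the two projections. They are proper, so the resulting sets are closed, and after six steps we obtain a dense set. Hence $\cF$ is a single orbit.

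It follows that $G$ is semisimple. Up to Frobenius, $\cF=G/Q$, $X=G/Q_1$ and $\cL=G/Q_2$, where the parabolic subgroups $Q_1,Q_2$ generate $G$ and each $Q_i/Q$ is a curve. So $Q_i$ arises from $Q$ by adding one simple root not joined to any simple root of the Levi factor of $Q$. The latter roots then form whole components of the Dynkin diagram. There are none, as $G$ acts faithfully. Thus $G$ has rank two and six positive roots, and is of type $G_2$.
\end{proof}

\begin{remark}
Recognizing a hexagon from an embedding with flat pencils is an idea that goes back to P. Cameron and W. Kantor \cite{CK} in the finite case. Here the embedding is available only on generic elements.
\end{remark}

\section{Flags of codimension one}

\subsection{Comparison of two polygons}
Let $\Gamma_{>r}$ be the graph formed by the flags of dimension greater than $r$. Its vertices are those of dimension at least $r$. Let $\Gamma'$ be another infinite definable $n$-gon. Suppose that $\Gamma_{>r}$ and $\Gamma'_{>r}$ have been identified equivariantly, where $0\leq r\leq n-1$. Such an identification preserves the fields $K(a)$.

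\begin{definition}
Vertices $w\in\Gamma$ and $w'\in\Gamma'$ of dimension at least $r-1$ are {\it twins} if they have a common neighbour transcendental over $(w,w')$. A flag $\{v,w\}$ of dimension $r=\dim v$ is {\it shared} if $w$ has a twin adjacent to $v$.
\end{definition}

By conjugation, twins have all their transcendental neighbours in common. So a twin is unique, and $K(w)=K(w')$. A vertex of dimension at least $r$ is its own twin. If $\dim w=r-1$, the flag $\{v,w\}$ is shared as soon as $w$ has a twin.

\begin{lemma}\label{lem:comp}
Let $\{v,w\}$ be an unshared flag of $\Gamma$ of dimension $r=\dim v$. Continue it freely to a path $v,w,\ldots,y$ of length $n-1$. Then $r=n-1$, and $v,y$ are joined in $\Gamma'$ by a path $z_0,\ldots,z_{n-1}$. This path is a free continuation, on both sides, of an unshared flag $\{z_{s-1},z_s\}$ of dimension $n-1$ with $z_{s-1}$ generic.
\end{lemma}

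\begin{proof}
By Lemma~\ref{lem:free}(3), $y$ is a vertex of both polygons. Since $\dim(y/v)=n-2$, parity shows that the geodesic $v=z_0,\ldots,z_{n-1}=y$ in $\Gamma'$ has length $n-1$. Its dimension is $r+n-2$.

This geodesic cannot lie in $\Gamma_{>r}$, because the geodesic in $\Gamma$ does not. Let $g=\{z_{s-1},z_s\}$ be its first flag of dimension at most $r$. Only $n-2$ further vertices occur. Hence $\dim g=r$, and the path is a free continuation of $g$.

Suppose that $s=1$. Then $w$ and $z_1$ are algebraic over $v$, and $z_2$ is transcendental over them. The path $z_2,\ldots,y$ lies in $\Gamma_{>r}$ and is free over $w$. As $d_\Gamma(w,y)=n-2$, Lemma~\ref{lem:free}(1) gives $d_\Gamma(w,z_2)=1$. Thus $z_1$ is a twin of $w$, a contradiction.

So $s\geq2$. The minimality of $s$ gives $\dim z_{s-1}=r$. Lemma~\ref{lem:free}(3) then yields
$$r=\dim v=\min\{r+s-1,\,n-1\},$$
and so $r=n-1$. If $g$ were shared, replacing $z_s$ by its twin would give a geodesic of $\Gamma$ from $v$ to $y$ beginning with a generic flag. This is impossible.
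\end{proof}

\begin{corollary}\label{cor:ext}
If $\Gamma_{>n-2}$ and $\Gamma'_{>n-2}$ are equivariantly isomorphic, then the polygons of $K$-points of $\Gamma$ and $\Gamma'$ are isomorphic.
\end{corollary}

\begin{proof}
Let $r\leq n-2$. By Lemmas~\ref{lem:free}(2) and~\ref{lem:comp}, all flags of dimension $r$ in both polygons are shared. Passing to twins therefore extends an equivariant isomorphism from $\Gamma_{>r}$ to $\Gamma_{>r-1}$. We descend to $r=0$ and take fixed points.
\end{proof}

\subsection{Comparison with the split polygon}
By Theorem~\ref{thm:gen}, we may apply the above to $\Gamma$ and a split polygon $\Delta$, with $r=n-1$. In this subsection, $d$ denotes the distance in $\Delta$, and $X\subset\P(V)$ is as in Subsection~\ref{subsec:ex}.

\begin{lemma}\label{lem:noflag}
Generic vertices adjacent in $\Gamma$ are adjacent in $\Delta$.
\end{lemma}

\begin{proof}
Suppose that $v,w$ are a counterexample. Then $d(v,w)\geq3$, and $v,w$ are algebraic over each other. Let $w,\ldots,a$ be a free path of length $n-2$. By Lemma~\ref{lem:free}(1), the predecessor of $a$ is opposite $v$. So it differs from the projection $b$ of $v$ on $a$ in $\Delta$.

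Thus $(w,b)$ determines $a$, and $\dim(b/v)=n-2$. The geodesic from $v$ to $b$ is therefore generic. If $\{a,b\}$ were generic, $\Gamma$ would contain a cycle of length at most $2n-2$. Hence the locus $D$ of $\{a,b\}$ is a divisor in the flag variety of $\Delta$. It maps onto both varieties of vertices.

The variety of pairs $(w_1,\{a_1,b_1\})$ with $\{a_1,b_1\}\in D$ and $d(w_1,a_1)\leq n-2$ is irreducible of dimension $2n-3$. So $(w,\{a,b\})$ is a generic point of it. Every point of its fiber over $w$ is a specialization of $\{a,b\}$ over $K(w)$. It therefore satisfies $d(b_1,v_1)\leq n-2$ for some conjugate $v_1$ of $v$ over $K(w)$.

Now take for $b_1$ the end of a free path of length $n-3$ from $w$, and choose $\{a_1,b_1\}\in D$. This gives a point of the fiber. But $b_1$ is opposite every $v_1$ by Lemma~\ref{lem:free}(1), a contradiction.
\end{proof}

We call a vertex of $\Gamma$ {\it new} if it has dimension $n-2$ and has no twin in $\Delta$.

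\begin{proposition}\label{prop:new}
Let $c$ be a new vertex, and let $C\subset X\subset\P(V)$ be the curve traced out by its generic neighbours. Then $n$ is even, $X=\P(V)$, and $C$ is a generic straight line through a $K$-point $o$ of $X$. Moreover, the generic points of the hyperplane $o^\perp$ have no twins in $\Gamma$.
\end{proposition}

\begin{proof}
Put $k=\overline{K(c)}$.

{\it Step 1: $C$ is a straight line.} Let $y$ be a vertex of the type opposite to that of $X$, generic over $k$. Every $x\in C\cap y^\perp$ is transcendental over $k$, so $\dim(y/k,x)=n-2$. The geodesic from $x$ to $y$ is then generic, and $x$ is the projection of $y$ on $c$ in $\Gamma$. Hence $y^\perp$ cuts out a divisor $e\cdot x$ on the normalization $\tilde C$.

As $y$ moves in a generic panel, $y^\perp$ moves in a pencil, and the projection $x$ moves as well. The pencil thus defines a purely inseparable map $\tilde C\to\P^1$ of degree $e$. So $\tilde C\cong\P^1$, and $e$ is a power of $p$. Every generic $y$ now restricts to a multiple of a form $(t-\tau)^e=t^e-\tau^e$. These forms span a two-dimensional space, while the generic $y$ span $V^*$. This proves Step~1.

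Let $x,x'$ be independent generic points of $C$ over $k$. Since $c$ is new, $C$ is not a panel of $\Delta$. Hence $d(x,x')\geq4$, and $n$ is $4$ or $6$.

{\it Step 2: a deleted vertex.} Take a path $x=a_0,\ldots,a_{n-3}$ free over $(c,x')$. The vertex $a_{n-4}$ is opposite $x'$. Let $z$ be the projection of $x'$ on $a_{n-3}$ in $\Delta$. Then
$$d(z,x)=d(z,x')=n-2,\qquad \dim(z/k,x,x')=n-3.$$
So $z$ is a generic point of a component of the $(n-3)$-dimensional set $X\cap C^\perp$, and is independent of $(x,x')$ over $k$. In particular, $x$ and $x'$ are conjugate over $\overline{k(z)}$.

The geodesics from $z$ to $x$ and to $x'$ are conjugate over this field, and they start with different flags. So these two flags are transcendental over $z$. All their other flags are generic. If $z$ had a twin in $\Gamma$, these geodesics together with $c$ would give a cycle of length at most $2n-2$. Thus $z$ has no twin, and in particular it is not generic.

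On the other hand, $\dim(x,z)\geq2n-4$ and $\dim(x/z)\leq n-2$. Hence the locus $Z$ of $z$ is a divisor in $X$.

{\it Step 3: $x$ and $x'$ are opposite.} Otherwise $n=6$ and $d(x,x')=4$. By homogeneity, $X$ contains the straight line joining any two vertices at distance four. So $X\cap x^\perp$ lies in the embedded tangent space of $X$ at $x$. By $(*)$, a linear form vanishing on $X\cap x^\perp$ is a multiple of $\langle x,\cdot\,\rangle$. Hence this set spans $x^\perp$, and $\dim V\leq7$.

By \eqref{eq:dim}, $X$ is either $\P^5$, or a smooth quadric with $p\neq2$. In both cases, $X\cap C^\perp$ is irreducible and contains the isotropic line $C$. Then $x\in Z$, which is absurd because $x$ is generic.

{\it Step 4: the point $o$.} By Step~3 and homogeneity, $X$ contains its general secant lines. So $X=\P(V)$. The linear spaces $C^\perp$ form a family of divisors in $Z$ of dimension $n-2\geq2$. Two general points of $Z$ lie in one of them. Hence $Z$ is a hyperplane $o^\perp$, defined over $K$, and $o\in C$. Since $C$ determines $c$ and $\dim c=n-2$, the line $C$ is generic among the lines through $o$.
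\end{proof}

\begin{remark}
Step~3 is related to the classification of geometric lines in Moufang hexagons; see \cite[Proposition~5.9]{BV}.
\end{remark}

We call $o$ a {\it centre} of $\Gamma$, and denote by $O$ the set of centres of both types. For $o\in O$, each generic straight line through $o$ belongs to exactly one new vertex. This vertex is adjacent to all generic vertices on that straight line.

\begin{proposition}\label{prop:deleted}
The unshared flags of $\Delta$ of dimension $n-1$ are exactly those containing a generic point of $o^\perp$ for some $o\in O$. The set $O$ is finite and determines $\Gamma$ up to isomorphism.
\end{proposition}

\begin{proof}
The flags described are unshared by Proposition~\ref{prop:new}. Conversely, let $\{v,w\}$ be an unshared flag of $\Delta$, with $v$ generic. Apply Lemma~\ref{lem:comp} with the two polygons interchanged. By Lemma~\ref{lem:noflag}, the vertex $z_s$ is new, so $s\leq n-2$. Let $o$ be its centre. Then
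$$z_{s-1},\ldots,z_1,v,w,\ldots,y=z_{n-1},\ldots,z_{s+1}$$
is a walk in $\Delta$ of length $2n-4$. Its middle vertex is orthogonal to $z_{s-1}$ and $z_{s+1}$, hence to $o$. All vertices of the walk other than $w$ are generic. So the middle vertex is $w$, and $w$ is a generic point of $o^\perp$.

Thus $O$ determines $\Gamma_{>n-2}$, and Corollary~\ref{cor:ext} applies. Finally, the identification of generic flags extends to dense open sets. For a generic vertex $v$, passing to twins is therefore a definable bijection between cofinite subsets of $\Gamma(v)$ and $\Delta(v)$. Each centre of the type of $v$ contributes a different new neighbour, so $O$ is finite.
\end{proof}

\begin{remark}\label{rem:cases}
If $O$ is empty, then $\Gamma$ is split. A centre requires $n$ to be even and $\dim V=n$. By \eqref{eq:dim}, only two cases remain:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
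\item $n=6$, $p=2$, and all centres have the same type;
\item $n=4$, and all centres are points of $W(K)$ unless $p=2$.
\end{enumerate}
\end{remark}

\section{The cases where $n=3$ and $6$}

\begin{proposition}\label{prop:36}
If $n=3$ or $6$, then $\Gamma$ is split.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:cases}, we may assume that $n=6$, $p=2$, and $O$ consists of $r>0$ points. We use Propositions~\ref{prop:new} and~\ref{prop:deleted}. A generic line of $\Delta$ loses its $r$ intersections with the hyperplanes $o^\perp$, and gains no point. A generic point gains $r$ lines and loses none. So the panels of lines of $\Gamma$ are in definable bijection with $\P^1$ minus $r$ points. The panels of points are in definable bijection with $\P^1$ plus $r$ points.

For fixed formulas, the existence of parameters giving such a hexagon and such bijections is a first-order statement. It therefore holds over $\overline\F_2$. Let $\F_q$ be a large finite field over which the parameters and an ordinary heptagon are defined. Geodesics of length less than six are unique, so the $\F_q$-points form a subhexagon. It is thick because it contains a heptagon \cite[Section~1.3]{VM}, and its order is $(s,t)=(q-r,q+r)$.

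By Feit and Higman \cite{FH}, $st$ is a square for every thick finite hexagon. But $q^2-r^2$ lies strictly between $(q-1)^2$ and $q^2$ when $q$ is large.
\end{proof}

\begin{corollary}
Suppose that a fixed system of polynomial equations and inequations over $\F_q$ defines a generalized hexagon over every $\F_{q^m}$, and that the orders are unbounded. Then all these hexagons are Moufang.
\end{corollary}

\begin{proof}
Their union is an infinite hexagon definable in $\overline\F_q$, hence split. Thick subpolygons of a Moufang polygon are Moufang \cite[Section~5.2]{VM}.
\end{proof}

\section{The case where $n=4$}

Let $\Delta$ be the symplectic quadrangle, with point set $\P^3$.

\begin{lemma}\label{lem:two}
If two distinct points $o,o'$ are centres, then $oo'$ is a line of $\Delta$ and is itself a centre. At most two points are centres.
\end{lemma}

\begin{proof}
Let $z$ be a generic point of the straight line $h=(oo')^\perp$, and let $\ell$ be a line of $\Delta$ through $z$, transcendental over $z$. Then $\dim\ell=2$, and the plane $z^\perp$ contains $o$, $o'$ and $\ell$. Take independent generic points $x_1,x_2$ of $\ell$, and put $x=ox_1\cap o'x_2$. All three points are generic. New lines join $x$ to $x_1$ and to $x_2$.

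As $\Gamma$ has no triangle, $\ell$ has no twin. By Proposition~\ref{prop:deleted}, $\ell$ meets a line $m\in O$. Since $\ell$ is generic through $z$, we have $z\in m$. Since $z$ is generic on $h$, we get $h=m$. Hence $oo'=m$.

If three points were centres, they would be pairwise collinear in $\Delta$, and so lie on one line $m$. In a generic plane containing $m$, take independent generic straight lines through the three centres. They give a triangle of new lines with generic vertices, a contradiction.
\end{proof}

\begin{lemma}\label{lem:inc}
If a point $o$ and a line $m$ are centres, then $o\in m$.
\end{lemma}

\begin{proof}
Here $p=2$. Let $\gamma$ be a new point with centre $m$, and let $\ell$ be a generic neighbour of $\gamma$. The generic neighbours of $\gamma$ lie on the straight line joining $m$ and $\ell$ in the space of lines. So they meet every line of $\Delta$ that meets both $m$ and $\ell$. They are thus the generic members of one ruling of a smooth quadric $S\subset\P^3$, and both rulings of $S$ consist of lines of $\Delta$. In particular, the tangent plane of $S$ at a point $x$ is $x^\perp$.

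Suppose that $o\notin m$. The unique line of $\Delta$ through $o$ meeting $m$ is defined over $K$, so it misses $\ell$. Hence $o\notin S$. Let $x_1$ be a generic point of $S$ over $K(\gamma)$. Since $o\notin x_1^\perp$, the line $ox_1$ meets $S$ in a second generic point $x_2$.

Let $\ell_i$ be the neighbour of $\gamma$ through $x_i$, and let $c$ be the new line given by $ox_1$. The flags $\{x_i,\ell_i\}$ are generic, and $\ell_1\neq\ell_2$. So $c,x_1,\ell_1,\gamma,\ell_2,x_2$ is a cycle of length six in $\Gamma$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT}]
By Theorem~\ref{thm:gen} and Proposition~\ref{prop:36}, we may assume that $n=4$. If $p\neq2$, no line is a centre, and Lemma~\ref{lem:two} gives $|O|\leq1$. If $p=2$, the dual of Lemma~\ref{lem:two} also holds. Together with Lemma~\ref{lem:inc}, this shows that $O$ is empty or is a path with at most three vertices.

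The group $G(K)$ is transitive on such paths of given length and type. So, by Proposition~\ref{prop:deleted}, the number $|O|$ determines $\Gamma$ up to isomorphism and duality.

This number counts the conjugacy classes of new vertices. It is $0$ for $W(K)$ and $1$ for the slanted quadrangle. For $p=2$, we compare the remaining examples with the split quadrangle $T_2$ of the conic, which has the same generic flags. In $T_2(\cH\setminus\{x\})$, the new vertices are the generic lines in the direction of the nucleus and the generic planes containing the direction $x$. Hence $|O|=2$. In $P(\cH;x,y)$, the generic planes containing the direction $y$ are new as well, and $|O|=3$. These examples account for all possible values of $|O|$.
\end{proof}

\end{document}
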